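# Conformal invariance of the dense loop O(n) model for n close to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the loop $O(n)$ model on the hexagonal lattice at Nienhuis' dense point $x=(2-\sqrt{2-n})^{-1/2}$. For all $n$ in an open interval around $1$, we prove that Smirnov's parafermionic observable has the conjectured holomorphic scaling limit, and that the interface converges to $\mathrm{SLE}_\kappa$ with $n=-2\cos(4\pi/\kappa)$. This extends Smirnov's theorem on critical site percolation, the case $n=1$, to values of $\kappa$ on both sides of $6$. The proof does not require positive association.

## 1. Introduction and statement of the main results

Background on the loop $O(n)$ model can be found in [PS19] and [Sm06]. Let $\mathbb T$ be the triangular lattice with unit edges, placed so that one family of lattice lines is vertical. A *domain* of mesh $\delta$ is the interior of a simple cycle of $\delta\mathbb T$. We identify an edge with its midpoint, and a triangle with its centre, which is a vertex of the dual hexagonal lattice.

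Let $a$ be a boundary edge of a domain $\Omega$, and let $e$ be any edge of $\overline\Omega$. A *configuration from $a$ to $e$* consists of a simple path $\gamma$ from $a$ to $e$ and a family of loops, all vertex-disjoint and drawn on the hexagonal lattice in $\Omega$. Its weight is
$$x^{\#\text{visited vertices}}\,n^{\#\text{loops}} .$$
We write $Z_\Omega(a,e)$ for the total weight, and $Z_\Omega$ for the total weight of configurations of loops alone. With $W(\gamma)$ the total turning of $\gamma$, the *parafermionic observable* is
$$F_{\Omega,a}(e)=\sum_{\text{configurations from $a$ to $e$}}\text{weight}\cdot e^{-i\sigma W(\gamma)} .$$
Throughout, the parameters lie on the dense curve of Nienhuis [Ni82]:
$$x=\frac1{\sqrt{2-\sqrt{2-n}}},\qquad \kappa=\frac{4\pi}{\arccos(-n/2)},\qquad \sigma=\frac3\kappa-\frac12. \tag{1}$$

Let $D$ be a Jordan domain with distinct boundary points $a,b$. Let $\Omega_\delta$ be domains of mesh $\delta\to0$ whose boundaries converge to $\partial D$ uniformly as parametrized curves, with boundary edges $a_\delta\to a$ and $b_\delta\to b$. Sample a configuration from $a_\delta$ to $b_\delta$ proportionally to its weight, and call its path $\gamma_\delta$. Curves are compared in the uniform distance up to reparametrization. For percolation the limit is known.

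**Theorem 1** ([Sm01], [CN07]). *If $n=x=1$, then $\gamma_\delta$ converges in law to chordal $\mathrm{SLE}_6$ in $(D,a,b)$.*

It is conjectured that the limit is $\mathrm{SLE}_\kappa$ along the whole curve (1); see [KN04] and [Sm06, Conjecture 3]. We prove this on an open arc.

**Theorem 2.** *There is $\varepsilon_0>0$ such that, for $0<|n-1|<\varepsilon_0$, the path $\gamma_\delta$ converges in law to chordal $\mathrm{SLE}_\kappa$ in $(D,a,b)$.*

The observable is known to satisfy only half of the discrete Cauchy–Riemann equations. Smirnov conjectured that its scaling limit is nevertheless holomorphic and conformally covariant; see [Sm06], [Sm10] and [CGS16, Section 1]. Our second result confirms this on the same arc.

**Theorem 3.** *Let $0<|n-1|<\varepsilon_0$ and $z_0\in D$. Let $\Psi$ map $D$ conformally onto the upper half-plane $\mathbb H$, with $\Psi(a)=\infty$. Then, locally uniformly in $z\in D$,*
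$$\frac{F_{\Omega_\delta,a_\delta}(z)}{F_{\Omega_\delta,a_\delta}(z_0)}\longrightarrow\left(\frac{\Psi'(z)}{\Psi'(z_0)}\right)^{\sigma},$$
*where the observable is evaluated at the nearest edges.*

*Remarks.*

i) The constant $\varepsilon_0$ is not explicit, and we do not treat values of $x$ off the curve (1). Theorem 3 normalizes by an interior value, so it does not identify the normalizing power of $\delta$.

ii) Besides Theorem 1, the case of this model settled in the literature is the critical Ising point $n=1$, $x=1/\sqrt3$ [CS12, CDHKS14]. Large loops were found for various $n\in[1,2]$ in [DGPS21], [CGHP20] and [GHZ25]. The FKG inequality of [DGPS21] needs $n\ge1$ and $nx^2\le1$, which excludes every parameter value in Theorem 2.

iii) Convergence to SLE for the square-lattice random-cluster model is the subject of the recent preprints [OAI26a] ($1\le q\le4$) and [OAI26b] ($0<q<1$). That is a different lattice model, and we use none of those results.

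iv) The proof has three parts. First, mixing and crossing estimates are proved together by induction on the scale. Second, since $\sigma$ is small, the phase $e^{-i\sigma W}$ changes little from one scale to the next. Together with rotational symmetry, this gives the missing Cauchy–Riemann equations in the limit. Third, rough boundaries are handled by taking quotients of two observables, in which the boundary effects cancel.

v) Several steps adapt known ideas. The mixing recursion is in the spirit of finite-size criteria such as [MOS94]. Crossing estimates without FKG, for rapidly decorrelating models close to a product measure, appear in [BG17]. Lemma 7 is modelled on the continuity lemma for crossing events in [SS11], and the reflection step after it comes from Smirnov's proof of the RSW theorem (see [We09]). Proposition 9 uses the perturbation method of Nagaev [Na57], and Lemma 11 is a ratio limit theorem of the kind introduced in [Ke86].

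### Organization of the paper

Section 2 sets up general boundary conditions and proves the mixing and crossing estimates. Sections 3.1 and 3.2 study the observable in the bulk and near the boundary. Theorems 3 and 2 are deduced in Sections 3.3 and 3.4.

## 2. Notation and preliminaries

Put $\varepsilon=|n-1|$, so that $x-1$ and $\sigma$ are $O(\varepsilon)$. The mesh is $1$ unless $\delta$ is mentioned. We write $B(z,r)$ for a disc, $\lambda B$ for its concentric dilate, and $A(z;r,s)$ for an annulus. Planar sets are identified with the sites they contain, and roundings by $O(1)$ are suppressed. We write $d_X(\mu,\mu')$ for the total variation distance between the marginals on $X$.

### 2.1. Boundary conditions

Colour sites by $+$ and $-$. A triangle carrying both colours has two bichromatic edges. Joining them through its centre produces the *interfaces*. If the two arcs of $\partial\Omega$ between $a$ and $b$ are coloured $+$ and $-$, the colourings of the interior sites correspond to the configurations from $a$ to $b$.

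A *system* consists of the following data:

- a finite set of triangles;
- a division of their vertices into *free* and *frozen* sites, such that all six triangles at a free site belong to the set;
- colours for the frozen sites;
- a pairing, not necessarily planar, of some of the *loose ends*, that is, of the bichromatic edges lying in just one triangle of the set.

A colouring of the free sites has probability proportional to $x^{\#\text{bichromatic triangles}}n^{\#\text{loops}}$, where loops are counted after gluing paired loose ends. We use the same letter for a system and its law. Two systems *agree* on a set if there they have the same triangles, free sites and frozen colours, and no loose ends.

Revealing colours, possibly by an exploration, gives another system. We may also *prune* a system: discard the triangles without free vertices, and record their connections in the pairing.

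Changing one colour changes the weight by a factor $1+O(\varepsilon)$. Consequently,
$$\text{the law of a bounded number of free sites is within $O(\varepsilon)$ of uniform.} \tag{2}$$

Let $A$ be a disc or an annulus. A set $U\subseteq A$ of free sites is *$+$clean in $A$* if

- every site of $A\setminus U$ adjacent to $U$ is frozen to $+$, and
- every site of $A\setminus U$ is joined to $A^c$ by a path avoiding $U$.

The second condition is automatic when $U$ is a union of components of $E\cap A$, with $E$ finite and $E^c$ connected. We define $-$clean sets in the same way. Our induction hypothesis involves a large absolute constant $L$, chosen in Section 2.3.

**Hypothesis $H(R)$.** *For every system, every $10\le r\le R$ and every $U$ that is $+$clean in $A(z;r,Lr)$, the probability that a $-$ path in $U$ crosses this annulus is at most $1/2$.*

Apply this successively in concentric annuli. If $U$ is $+$clean in $A(z;t,s)$ and $10\le t\le s\le R$, we get
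$$\mu(\text{a $-$ path in $U$ crosses }A(z;t,s))\le 2(t/s)^{c},\qquad c=\log2/\log L. \tag{3}$$
The same bound holds for interfaces running along sites of $U$, since their $-$ side lies in $U$.

A system is *tame* in a disc if its free sites there split into a $+$clean and a $-$clean set, and none of its bichromatic edges there has two frozen ends. This property passes to smaller discs. Let $N(B)$ be the maximal number of disjoint interface arcs from $B$ to $(2B)^c$.

**Lemma 4.** *Assume $H(R)$. If $B$ has radius $r\le R$ and $\mu$ is tame in $3B$, then $\mu(N(B)\ge M)\le Ce^{-M/C}$, with $C=C(L)$.*

*Proof.* For $r\le100L$, the variable $N(B)$ is bounded. Otherwise cover the boundary of $\frac32B$ by $O(L)$ discs $B(y,r/4L)$. Every arc counted by $N(B)$ crosses some $A(y;r/4L,r/4)$. Either its $-$ side lies in the $+$clean set, or its $+$ side lies in the $-$clean set.

Consider the first kind. A $-$ cluster of the annulus borders at most two crossing interfaces. Reveal the $-$ clusters touching the inner circle one at a time, together with their $+$ boundaries. After each step the unrevealed part of the $+$clean set is still $+$clean. Hence there are $k$ or more crossing clusters with probability at most $2^{-k}$. The second kind is symmetric. $\square$

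### 2.2. The mixing argument

**Proposition 5.** *For all $\eta,\Lambda>0$ there is $\varepsilon_1=\varepsilon_1(\eta,\Lambda,L)>0$ with the following property. Assume $\varepsilon\le\varepsilon_1$ and $H(R)$. Let $r\le R$, and let $X$ have diameter at most $\Lambda r$. Suppose that, for every $z\in X$, the system $\mu$ is tame in $B(z,3r)$ and agrees there with $\mu'$. Then $d_X(\mu,\mu')\le\eta$.*

For $r\le1000$ this follows from (2), provided only that the two systems coincide on $X$.

*Proof.* Let $\mu_Y$ be the random system obtained by revealing a set $Y$, without pruning. For a disc $B$, put
$$\tau(B,Y)=\sup\{d_B(\nu,\nu'):\ \nu,\nu'\text{ agree with }\mu_Y\text{ on }2B\}.$$
This is a function of the colours revealed in $2B$. Let $\Phi(s)$ be the supremum of $\mu[\tau(B,Y)]$ over all discs $B$ of radius $s$, all sets $Y$, and all $\mu$ tame in $3B$.

Suppose that $X$ is covered by $B_1,\dots,B_m$, and that $\nu,\nu'$ agree with $\mu_Y$ on $\bigcup 2B_i$. Reveal $X\cap B_1,X\cap B_2,\dots$ in both systems, each time with an optimal coupling. Until the first failure the revealed colours are those of $\nu$. Therefore
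$$d_X(\nu,\nu')\le\sum_{i}\nu[\tau(B_i,Y_i)],\qquad Y_i=Y\cup\Big(X\cap\bigcup_{j<i}B_j\Big). \tag{4}$$
The right side does not involve $\nu'$. By (4) with $Y=\emptyset$, it suffices to show that, for any given small $\eta$, we have $\Phi(s)\le\eta$ for all $s\le R$ when $\varepsilon$ is small. For $s\le1000$ this follows from (2).

Let $B=B(z,100s)$ with $10\le s\le R$, and let $\mu$ be tame in $3B$. Consider the layers
$$A_1=A(z;150s,160s),\qquad A_2=A(z;110s,120s).$$
Cover each by $m$ discs of radius $s$ centred in it, where $m$ is an absolute constant. Say that two colourings *match* on $A_j$ if they are equal there and at most $mM$ interfaces cross $A_j$. Let $\rho_j$ be the least number such that any two systems agreeing with $\mu_Y$ on the $2s$-neighbourhood of $A_j$ can be coupled to match with probability at least $1-\rho_j$.

Let $\mathcal F_j$ be generated by the colours outside the $3s$-neighbourhood of $A_j$. Compare both systems with $\nu=\mu_Y(\,\cdot\mid\mathcal F_j)$ using (4), and then average over the colours of $Y$. With Lemma 4 this gives
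$$\mu[\rho_j\mid\mathcal F_j]\le 2m\Phi(s)+mCe^{-M/C}.$$
Since $\rho_1$ is $\mathcal F_2$-measurable, $\mu[\rho_1\rho_2]$ is at most the square of the right side.

Now take two systems agreeing with $\mu_Y$ on $2B$. Try to match them on $A_1$ and, if this fails, on $A_2$. Both attempts fail with probability at most $\rho_1\rho_2$.

After a match, reveal everything on the outer side of the matched layer. A colouring of the enclosed disc then has the same weight in the two systems, apart from a constant factor and the contribution of loops crossing the layer. There are at most $mM$ such loops, so the two conditional laws are within $O(mM\varepsilon)$. Thus
$$\Phi(100s)\le\big(2m\Phi(s)+mCe^{-M/C}\big)^2+O(mM\varepsilon).$$
Take $\eta\le1/(18m^2)$. Choose $M$ with $Ce^{-M/C}\le\eta$, and then $\varepsilon$ so small that the last term is at most $\eta/2$. Then $\Phi(s)\le\eta$ implies $\Phi(100s)\le\eta$. $\square$

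### 2.3. The crossing estimate

**Proposition 6.** *There is an absolute constant $L$ such that, for all sufficiently small $\varepsilon$, $H(R)$ holds for every $R$.*

We first show that a $+$ path which nearly reaches a $+$ boundary is likely to be connected to it. Draw sites as hexagons. A *quad* is a Jordan domain $Q$ made of free hexagons, with its boundary divided into consecutive arcs $S_1,J_1,S_2,J_2$. The arc $S_i$ is *positive* if the hexagons outside $Q$ along it are frozen to $+$.

Let $\operatorname{dist}_Q$ denote the least diameter of a path in $\overline Q$ joining two sets. Let $S_i^t$ be the set of hexagons of $Q$ within distance $t$ of $S_i$ in this sense. Finally, let $\mathcal C(E)$ be the event that $Q$ has a $+$ crossing from $S_1$ to $S_2$ after the set $E$ is recoloured $+$.

**Lemma 7.** *Assume $H(R)$, $10\le t\le s\le R$ and $\operatorname{dist}_Q(J_1,J_2)\ge s$. The following hold with $C,c>0$ depending only on $L$.*

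*(a) If $S_1$ is positive, $\operatorname{dist}_Q(S_1,S_2)\ge s$ and $E\subseteq S_2^t$, then $\mu\big(\mathcal C(E\cup S_1^t)\setminus\mathcal C(E)\big)\le C(t/s)^c$.*

*(b) If $S_1$ and $S_2$ are positive, then $\mu\big(\mathcal C(S_1^t\cup S_2^t)\setminus\mathcal C(\emptyset)\big)\le C(t/s)^c$.*

*Proof.* We may assume that $t/s$ is small.

(a) Recolour $E$. Call a path in $\overline Q$ a *link* if it has diameter at most $2t$ and one end on $S_1$. On the event in question, the $+$ cluster of $S_2$ is separated from $S_1$ by an interface from $J_1$ to $J_2$, and this interface meets a link. Every link is at $\operatorname{dist}_Q$ at least $s/3$ from $J_1$ or from $J_2$. By symmetry we consider only links far from $J_2$.

Regard $S_2$ as $+$ and $J_1$ as $-$. Explore the interface from their common corner until it first meets such a link $\lambda$, at a point $y$. The explored curve, continued along $\lambda$ to $S_1$, cuts $Q$. Let $Q'$ be the part bordering $J_2$.

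The unrevealed sites joined to $\lambda$ within $Q'\cap B(y,s/10)$ form a $+$clean set in $A(y;3t,s/10)$, because there they border only $S_1$ and the $+$ side of the explored curve. If $\mathcal C(E)$ fails, there is a $-$ crossing from $J_1$ to $J_2$. It must pass through $\lambda$ and then cross the annulus in this clean set. Now apply (3).

(b) Suppose first that a path of diameter at most $\sqrt{st}$ joins $S_1$ to $S_2$. It is far from $J_1$ or from $J_2$, and every $-$ crossing passes through it, so (3) applies as above. Otherwise apply (a) twice, with $\sqrt{st}$ in place of $s$: first with $E=S_2^t$, and then with $E=\emptyset$ and the roles of $S_1,S_2$ exchanged. $\square$

*Proof of Proposition 6.* We find absolute constants $K,c_0>0$ for which the following holds.

**Claim.** *Let $L\ge K$. Suppose that $R\ge R_0(L)$, that $\varepsilon$ is small in terms of $L$, and that $H(R)$ holds. Then, for $R\le r\le2LR$, a $+$clean set in $A(z;r,Kr)$ contains a $-$ crossing with probability at most $1-c_0$.*

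Given the claim, take $L=K^j$ so large that $(1-c_0)^j\le1/2$ and that critical percolation crosses $A(z;r,Lr)$ with probability at most $1/4$. The latter is possible by the classical RSW theorem. Then (2) gives $H(R_0)$ for small $\varepsilon$, and the claim shows that $H(R)$ implies $H(2R)$.

To prove the claim, put $t=\theta R$. Below, $o(1)$ denotes an error that can be made arbitrarily small by taking $\theta$ small, then $R_0$ large and $\varepsilon$ small, all depending only on $L$. Lemma 7 is used with $s=R/3$. Everything takes place in $B(z,L^4R)$.

Let $P$ be a system in which $B(z,L^5R)$ is free. Proposition 5 gives:

> (M) For any system, the law of the sites at distance at least $t/10$ from its non-free sites is within $o(1)$ of their law under $P$.

In particular, up to $o(1)$, the measure $P$ is invariant under lattice symmetries and colour reversal, and sets at distance at least $t$ are independent.

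*Step 1: long rectangles.* Measure lengths in a unit between $R$ and $L^3R$. Let $q(l,h)$ be the $P$-probability of a horizontal $+$ crossing of an $l\times h$ rectangle. Duality in a lattice rhombus gives $q(1,2)\ge\frac12-o(1)$. We show that, for bounded $l,h\ge1$,
$$q(3l/2,\,h+1)\ge q(l,h)^2/4-o(1). \tag{5}$$

Reveal from above the highest $+$ crossing $g$ of $[-l,0]\times[0,h]$, if there is one. Let $g'$ be its mirror image in a vertical lattice line about $t/4$ lattice units to the right of this rectangle. Join the inner ends of $g$ and $g'$ by a symmetric, nearly horizontal lattice path $I$.

Let $\mathcal R$ be the symmetric rectangle with left side $\{-l\}\times[-1,h]$, and let $Q$ be its part below $g\cup I\cup g'$. Let $S_1$ be the boundary of $Q$ along $g$. Let $S_2$ consist of its right side and the right half of its bottom.

By duality and symmetry, a fresh sample of $P$ has a $+$ path in $Q$ from $S_2$ to $g\cup I$ with probability at least $\frac12-o(1)$. Such a path implies $\mathcal C(S_1^t)$. A segment of length $t/10$ from $Q$ to a revealed site must leave $Q$ through $g\cup I$. Hence the sites of $Q\setminus S_1^t$ are at distance at least $t/10$ from the revealed ones.

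By (M) and Lemma 7(a), the event
$$\mathcal E=\{\text{a $+$ path in $\mathcal R$ joins the left side to the right side or to the right half of the bottom}\}$$
has probability at least $q(l,h)/2-o(1)$. So does its mirror image $\mathcal E'$.

Start again, and on $\mathcal E$ reveal the path $g$ realizing it that is closest to the left half of the bottom. If $g$ reaches abscissa $l/2$, we already have the crossing required in (5). Otherwise let $Q$ be the unrevealed component containing the right side. Let $S_2$ be that side, and let $S_1$ be the boundary along $g$.

A path realizing $\mathcal E'$, followed from the right side, either reaches $S_1^t$ or reaches the left side within $Q\setminus S_1^t$. By (M) and Lemma 7(a), the conditional probability of a horizontal crossing of $\mathcal R$ is therefore at least $P(\mathcal E')-o(1)$. This proves (5).

A bounded number of iterations shows that rectangles of a fixed size and of aspect ratio $100$ are crossed lengthwise with probability at least $c_1-o(1)$, where $c_1>0$ is absolute.

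*Step 2: circuits.* Arrange four such rectangles around the unit disc in the shape of the sign \#. Two are horizontal, two are rotated by $\pi/3$, and parallel ones are ten widths apart. Reveal the highest crossing $g_1$ of the upper rectangle and the lowest crossing $g_2$ of the lower one. Both exist with probability at least $c_1^2-o(1)$.

On each side of each slanted rectangle, at unit distance from it, draw a parallel segment from $g_1$ to $g_2$ across the central strip. The four segments cut out two disjoint quads, with positive sides along $g_1$ and $g_2$. A lengthwise crossing of a slanted rectangle contains a crossing of its quad that stays away from the segments.

By (M) and Lemma 7(b), both quads have $+$ crossings with conditional probability at least $c_1^2-o(1)$. These crossings and $g_1,g_2$ surround the unit disc. Hence there is an absolute $K_0$ such that, in lattice units,
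$$P\big(\text{there is a $+$ circuit around }z\text{ in }A(z;\rho,K_0\rho)\big)\ge c_1^4-o(1),\qquad R\le\rho\le L^3R. \tag{6}$$

*Step 3: clean sets.* Put $K_1=64K_0$, $K=K_1^3$ and $c_0=c_1^4/2$. Let $U$ be $+$clean in $A(z;r,Kr)$, and divide this annulus into three annuli of ratio $K_1$. If $U$ contains the middle one, (M) and (6) prove the claim.

Otherwise $U^c$ crosses one of the other two, say $A(z;\rho,K_1\rho)$. Intersect $U$ with this annulus, reveal all other sites, and prune. By Proposition 5, at a cost $o(1)$ for events in $A(z;2\rho,32K_0\rho)$, we may assume that all frozen sites are $+$. Now $U^c$ is connected, so every component of $U$ is a Jordan domain.

Let $V_1$ be a component of $U\cap A(z;2\rho,4\rho)$, and let $V_2$ be a component of $U\cap A(z;16K_0\rho,32K_0\rho)$. Suppose they lie in the same component of $U$. By simple connectivity, exactly one component $Q(V_1,V_2)$ of $U\setminus(V_1\cup V_2)$ borders both. It is a quad in which $J_i$ is the boundary along $V_i$ and both $S_1,S_2$ are positive.

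A circuit in $A(z;8\rho,8K_0\rho)$ separates $J_1$ from $J_2$ and stays far from them. So by (M) and (6), with probability at least $c_1^4-o(1)$, the event $\mathcal C(S_1^t\cup S_2^t)$ occurs in all these quads simultaneously.

Suppose that $U$ nevertheless has a $-$ crossing. Then for some pair, both $V_1$ and $V_2$ contain $-$ crossings of their annuli, while $\mathcal C(\emptyset)$ fails in $Q(V_1,V_2)$. The crossings of $V_1$ and $V_2$ are determined outside this quad. Apply Lemma 7(b) conditionally on them and sum over pairs. The total probability is at most
$$C\theta^c\,\mu[N_1N_2],$$
where $N_i$ is the number of crossed components $V_i$. The cluster count in the proof of Lemma 4 gives $\mu[N_1N_2]\le C(L)$. The bound is therefore $o(1)$, and the claim follows. $\square$

From now on (3), Lemma 4 and Proposition 5 are available at all scales.

## 3. Proof of Theorems 2 and 3

We begin with Smirnov's identity [Sm10]; see also [EGGL12, Lemma 1]. Write $F=F_{\Omega,a}$.

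**Lemma 8.** *For every triangle $v$ of $\Omega$ we have $\sum_e(e-v)F(e)=0$, the sum being over the three edges of $v$.*

*Proof.* Fix the configuration outside $v$. Either one or three strands arrive at $v$, and in each case there are three ways to complete the configuration. Their contributions add up to a multiple of, respectively,
$$1+2x\cos\frac{(2+\sigma)\pi}3\qquad\text{or}\qquad n+2\cos\frac{(2+4\sigma)\pi}3 .$$
Both vanish by (1). $\square$

### 3.1. The observable in the bulk

Let $F(v)$ be the average of $F$ over the edges of $v$. Let $Z_\Omega(a,v)$ be the total weight of the configurations ending at one of these edges, and let $\mathbb E$ be the corresponding expectation. Thus
$$F(v)=\tfrac13Z_\Omega(a,v)\,\mathbb E e^{-i\sigma W}.$$

These configurations are also described by colourings. Choose a *cut*, that is, a hexagonal path from $v$ to $a$. Colour $\partial\Omega$ by $+$, and declare an edge crossed by the cut to be bichromatic when its ends have equal colours. Given the colours at the corners of $v$ and the final edge of $\gamma$, we obtain a system in any region avoided by the cut.

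The cut can be moved by reversing the colours it sweeps over. Proposition 5 therefore also applies to annuli around $v$, since each term of (4) involves only one disc, which the cut can be made to avoid.

We need two facts about turning. First, all simple paths between boundary edges $a,b$ have the same turning $w(a,b)$. It differs by $\pm\pi$ from the turning of a boundary arc between them, so $w(a,b)+w(b,b')=w(a,b')+O(1)$. The second fact is the following.

> (W) Let $\gamma$ be a simple polygonal path from $a$ to $z\in\Omega$. Let $y\in\gamma$, and suppose that the segment $I=(y,z]$ lies in $\Omega$ and avoids the part of $\gamma$ before $y$. Then the turning of $\gamma$ after $y$ is $O(N+1)$, where $N$ is the number of its excursions from $I$ that go around $z$.

Indeed, by Hopf's secant argument, the turning of a simple path from $a$ to $z$ is the sum of the increments of $\arg(\gamma-a)$ and $\arg(\gamma-z)$. The first does not depend on the path. Each excursion from $I$ contributes $0$ or $\pm2\pi$ to the second, and the final piece contributes at most $2\pi$ in absolute value. Comparing $\gamma$ with the path that follows $I$ after $y$ gives (W).

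**Proposition 9.** *There are $d_0,c,C>0$ such that the following holds for small $\varepsilon$. Let $v$ be at distance $d\ge d_0$ from $\partial\Omega$, and let $e_v$ be a boundary edge that can be reached from $v$ by a segment in $\Omega$. Then $F(v)\ne0$, and for each edge $e$ of $v$,*
$$\big|\arg\big(e^{i\sigma w(a,e_v)}F(v)\big)\big|\le\tfrac18,\qquad \Big|\frac{F(e)}{F(v)}-1\Big|\le Cd^{-c}. \tag{7}$$

*Proof.* Fix $\eta=1/100$ and a new large constant $K$. For $k\ge0$, let $\Delta_k$ be an equilateral lattice triangle centred at $v$, with inradius $r_k\approx K^{k+1}$.

A *state of level $k$* consists of any domain containing $\Delta_k$, a boundary edge of it as the source, and the restriction of a configuration to the outside of $\Delta_k$. It determines $\gamma$ up to its first visit to $\Delta_k$. Let $W_k$ be the turning up to that time.

Put $\chi=(e-v)/|e-v|$, where $e$ is the final edge of $\gamma$. For $g\in\{1,\chi,\bar\chi\}$, define on states of level $k$
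$$u_k(X)=\mathbb E\big[g\,e^{-i\sigma(W-W_k)}\mid X\big].$$
Its supremum norm $\|u_k\|$ is non-increasing in $k$.

*Loss of memory.* Explore $\gamma$ until it reaches $\Delta_k$. In the unvisited triangles, run the cut from $v$ to the tip inside $\Delta_k$. Then all frozen sites are $+$. By (3), if $K$ is large, then with probability at least $1-\eta/2$ exactly one interface crosses the region between $\Delta_k$ and $\partial B(v,r_{k+1}/2)$.

On this event $u_k$ depends only on the configuration in that region. By Proposition 5, the law of this configuration varies by at most $\eta/4$ over all states of level $k+1$. Hence any two such states $X,X'$ satisfy
$$\big|\mathbb E[u_k\mid X]-\mathbb E[u_k\mid X']\big|\le2\eta\|u_k\|. \tag{8}$$

*Smallness of the phases.* Stop $\gamma$ on reaching $\Delta_k$, continue it straight to $v$, and apply (W) with $y$ its first point on $\Delta_{k+1}$. Each excursion counted in (W) has diameter at least $r_k$ and starts in $\Delta_{k+1}$. Their number is thus at most $\sum_iN(B_i)$, for boundedly many discs of radius $r_k/1000$ lying well away from $v$ and $y$. By Lemma 4, $W_k-W_{k+1}$ is tight, uniformly in $k$ and in the state of level $k+2$. As $\sigma$ is small,
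$$\mathbb E\big[\,|e^{-i\sigma(W_k-W_{k+1})}-1|\;\big|\;\text{state of level }k+2\big]\le\eta. \tag{9}$$

Choose an even $l$ with $r_{l+2}\le d\le r_{l+5}$. Enlarge $\Delta_{l+2}$ one row at a time, going round its three sides, until it touches $\partial\Omega$. Call the result $\Delta$, and explore $\gamma$ until it reaches $\Delta$. The turning so far is $w(a,e_v)+O(1)$, because a chord of $\Delta$ continues the path to the boundary.

Now apply the preceding argument between $\Delta$ and $\Delta_{l+1}$. For each disc $B_i$, the cut from $v$ to the tip can be drawn in $\Delta\setminus3B_i$, and the pruned system is then tame in $3B_i$. Hence
$$\mathbb E\,\big|e^{-i\sigma(W_{l+1}-w(a,e_v))}-1\big|\le\eta. \tag{10}$$
Also, $W-W_0$ is bounded, by (W).

*The recursion.* Put $p_k=\mathbb E[u_k\mid X]$ for one fixed state $X$ of level $k+1$. We have
$$u_{k+1}=\mathbb E\big[e^{-i\sigma(W_k-W_{k+1})}u_k\mid\text{state of level }k+1\big].$$
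So (8) and (9) give
$$\mathbb E\big[\,|u_{k+1}-p_k|\;\big|\;\text{state of level }k+2\big]\le3\eta\|u_k\|. \tag{11}$$
It follows that
$$\|u_{k+2}\|\le|p_k|+3\eta\|u_k\|,\qquad |p_{k+2}-p_k|\le6\eta\|u_k\|. \tag{12}$$

Take $g=\chi$ or $\bar\chi$. Rotating a state by $2\pi/3$ multiplies $u_k$ by $e^{\pm2\pi i/3}$. Thus (8) gives $|p_k|\le2\eta\|u_k\|$, and (12) gives
$$|\mathbb E\,ge^{-i\sigma W}|\le\|u_l\|\le(0.05)^{l/2}.$$

Now take $g=1$. Then $u_0$ is uniformly close to $1$. By (12), the inequality $\|u_k\|\le2|p_k|$ persists for all even $k$, and $|p_{k+2}/p_k-1|\le0.12$. Reflecting a state conjugates $u_k$, so (8) gives $|\operatorname{Im}p_k|\le0.02|p_k|$. Therefore $|p_l|\ge\frac12(0.88)^{l/2}$ and $|\arg p_l|\le0.03$. By (10) and (11),
$$\big|e^{i\sigma w(a,e_v)}\mathbb Ee^{-i\sigma W}-p_l\big|\le4\eta\|u_l\|\le0.08\,|p_l| .$$
This proves the first bound in (7). The second follows by Fourier inversion on the three edges of $v$, since $(0.05/0.88)^{l/2}\le Cd^{-c}$. $\square$

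We record one more consequence, with $g=1$:
$$\Theta:=\mathbb E[e^{-i\sigma W}\mid\text{state of level }l+1]\quad\text{satisfies}\quad|\Theta|\le\|u_l\|\le3\,|\mathbb Ee^{-i\sigma W}|. \tag{13}$$
Here $\|u_l\|$ does not depend on $\Omega$ or $a$.

Call a sequence of domains $\Omega_\delta$ *convergent* if it comes with conformal maps $\phi_\delta:\Omega_\delta\to\mathbb H$ whose inverses converge locally uniformly to a conformal map $\phi^{-1}$. No regularity of the boundaries is assumed.

**Lemma 10.** *Let $z_0$ lie in the limit domain of a convergent sequence. The functions $f=F/F(z_0)$ have locally uniform subsequential limits, and these are holomorphic and zero-free.*

*Proof.* Regard $f$ as constant on triangles. It suffices to work in a disc $B(z_0,\rho)$ whose double lies in the limit domain. For $v,v'$ in this disc, $w(e_v,e_{v'})=O(1)$. So by (7), the values of $f$ there lie in a sector of angle $1/2$.

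Multiply the identity of Lemma 8 by $\psi(v)$, where $\psi$ is a test function, and sum over $v$. Use Taylor's formula, the identity $\sum_e(e-v)^2=0$, and (7), in which we may take $c\le1$. This gives
$$\Big|\int f\,\bar\partial\psi\Big|\le C\int|f|\big(\delta^c|D\psi|+\delta|D^2\psi|\big), \tag{14}$$
where the derivatives on the right are maximized over $\delta$-neighbourhoods.

Let $\varphi$ be a smooth radial probability density, supported in the unit disc and positive inside it. Let $\varphi_s$ be its rescaling to radius $s$, and put $s_0=\delta^{1-c/2}$. By (7), $f$ varies by a factor $1+O(\delta^{c/2})$ over distances up to $s_0$.

For $s>s_0$, we have $\varphi_s-\varphi_{s_0}=\bar\partial\psi$, where $\psi$ is supported in $B(0,s)$ and $|D^j\psi(\zeta)|\le C(|\zeta|+s_0)^{-j-1}$ for $j\le2$. Thus (14) gives, uniformly over all discs $B(z,s)\subseteq B(z_0,\rho)$,
$$|f(z)-f*\varphi_s(z)|\le o(1)\sup_{B(z,s)}|f|. \tag{15}$$

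Suppose that $|f(z)|\le C_1|f(z')|$ whenever $z,z'\in B(z_0,\rho-10t)$ and $|z-z'|\le t$. This holds for $t=\delta$. Take $z,z'\in B(z_0,\rho-20t)$ with $|z-z'|\le2t$. The sector condition gives $|f*\varphi_{2t}(z)|\le C_2|f*\varphi_{8t}(z')|$, with $C_2\ge1$ absolute. By (15),
$$|f(z)|\le\big(C_2+o(1)C_1^8\big)|f(z')|.$$
With $C_1=2C_2$, the supposition therefore passes from $t$ to $2t$.

So $|f|$ is locally bounded above and below. By (15) with $s$ fixed, $f$ is within $o(1)$ of an equicontinuous family. Its limits are holomorphic by (14). $\square$

### 3.2. A ratio limit lemma

A *channel* is the part of a domain between two disjoint crosscuts, called its left and right ends. Its two sides lie on the boundary, and its *modulus* is the extremal distance between the ends. We require that every crosscut of the channel joining its sides has diameter at least half a lattice unit.

**Lemma 11.** *Let $\Omega$ and $\Omega'$ coincide in a channel of modulus $M$ and to its right. Let $a\in\partial\Omega$ and $a'\in\partial\Omega'$ lie to its left, and let $b,b'$ be boundary edges to its right. Then, uniformly as $M\to\infty$,*
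$$\frac{Z_\Omega(b,b')}{Z_\Omega}=(1+o(1))\frac{Z_{\Omega'}(b,b')}{Z_{\Omega'}}, \tag{16}$$
$$\frac{F_{\Omega,a}(v)}{F_{\Omega',a'}(v)}=(1+o(1))\frac{F_{\Omega,a}(b)}{F_{\Omega',a'}(b)}. \tag{17}$$
*In (17) we assume, for each of the two domains, that the distance $d$ from $v$ to the boundary is at least $d_0$, and that $B(v,d/2)$ lies to the right of the channel.*

*Proof.* Each statement involves four measures $P_{ij}$ with partition functions $Z_{ij}$, where $i\in\{1,2\}$ specifies the left data and $j\in\{1,2\}$ the right data. In (16), the left data are $\Omega$ or $\Omega'$, and the right data are the pair $b,b'$ or nothing. In (17), they are $(\Omega,a)$ or $(\Omega',a')$, and $v$ or $b$. Place any cut to the right of the channel, so that the sides have the same colours in all four measures.

*Gates.* Fix a large constant $K$. Divide the channel into $k+1$ subchannels of large constant modulus, with $k$ proportional to $M$. In one of them, let $\ell$ be the infimum of the diameters of crosscuts joining the sides. Choose such a crosscut $\lambda$ of diameter at most $2\ell$ and a point $z\in\lambda$. Put $s=100K\ell$.

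The crosscut $\lambda$ cannot be joined to both ends within $B(z,3Ks)$. Otherwise every crosscut joining the sides would have length at least $\ell/2$ in $B(z,4Ks)$, and the modulus would be $O(K^4)$. Choose an end to which it is not so joined.

Consider the component of $\Omega\cap B(z,s)$ containing $\lambda$. One of its circular boundary arcs, say $\lambda'$, separates $\lambda$ from the chosen end. Let $X\subset V$ be the components containing $\lambda'$ of
$$\Omega\cap A(z;s/K,Ks)\qquad\text{and}\qquad\Omega\cap A(z;s/2K,2Ks).$$
The set $V$ meets neither $\lambda$ nor the chosen end, so it lies in the subchannel. We call $X$ the *gate*. Its colouring is that of the triangles meeting it.

Reveal all sites outside $V$ and prune. A connected subset of $V$ of diameter less than $\ell$ touches at most one side. So the system is tame in discs of radius $\ell/6$ centred in $X$. By Proposition 5, or by (2) if $\ell$ is bounded, the law of the gate varies by at most $1/20$ over the four measures and all conditionings outside $V$.

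An *exit* is a circular boundary arc of $X$. A *through strand* is an interface arc in $X$ from an exit left of $\lambda'$ to an exit right of $\lambda'$. Call the gate *good* if it has at most one through strand. Between its left exit and its first visit to $\lambda'$, a through strand crosses $A(z;s/K,s)$ or $A(z;s,Ks)$.

In the case of (16), both sides have the same colour, so (3) bounds the probability of a through strand by $O(K^{-c})$.

In the case of (17), explore $\gamma$ until it first reaches $\lambda'$. It divides the region left of $\lambda'$ into a part bordered by $+$ and a part bordered by $-$. Apart from the strand containing the tip, every through strand crosses one of the two annuli in one of these parts. Again (3) gives probability $O(K^{-c})$.

Thus, for $K$ large, a gate is good with probability at least $9/10$ under any conditioning outside $V$.

*Factorization.* Given a good colouring of a gate, no loop passes through it from left to right. The weight therefore factors into a left part and a right part.

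Couple $P_{1j}$ and $P_{2j}$ on the first $k$ gates in turn, from left to right. Each attempt produces the same good colouring with probability at least $1/2$. After a success, sample everything to the right identically. The coupling fails with probability at most $2^{-k}$.

It follows that, on the last gate, $P_{2j}(\omega)/P_{1j}(\omega)=1+o(1)$ outside a set of colourings $\omega$ of $P_{1j}$-probability $o(1)$. The laws $P_{11}$ and $P_{12}$ are within $1/20$ there, so some good $\omega$ satisfies this estimate for both $j$. For this $\omega$, factorization gives
$$\frac{Z_{11}Z_{22}}{Z_{12}Z_{21}}=\frac{P_{12}(\omega)P_{21}(\omega)}{P_{11}(\omega)P_{22}(\omega)}=1+o(1). \tag{18}$$
This proves (16).

*Phases.* Use the same coupling with right data $v$. On success, the two paths coincide from the start of the through strand. They leave it into a subdomain that neither has visited before, from which both could be continued in the same way to the boundary. So their turnings differ by exactly
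$$T=w_\Omega(a,b)-w_{\Omega'}(a',b),$$
a number that does not change as $b$ moves along the common boundary.

The distances from $v$ to the two boundaries differ by a factor at most $2$, so we may use the same $l$ in (13). On success, $\Theta=e^{-i\sigma T}\Theta'$. Hence (13) gives
$$|\mathbb E\Theta-e^{-i\sigma T}\mathbb E\Theta'|\le6\cdot2^{-k}|\mathbb E\Theta'|.$$
Together with (18), this proves (17). $\square$

### 3.3. Proof of Theorem 3

Fix a convergent sequence $\Omega_\delta$. We pass to subsequences freely and drop the index $\delta$. For boundary edges $a,a',b,b'$, the limits of their images in $\mathbb R$ are denoted by $\alpha,\alpha',\beta,\beta'$. By the Beurling estimate, the harmonic measure of any single edge tends to zero. Thus every real number occurs as such a limit, and the preimage of a fixed half-annulus is a channel for small $\delta$.

Let $f_a$ be a limit of $F_{\Omega,a}/F_{\Omega,a}(z_0)$, and put
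$$G_\Omega=f_a\cdot\Big(\frac{\phi'}{(\phi-\alpha)^2}\Big)^{-\sigma}.$$
Theorem 3 asserts that this function is constant.

**Lemma 12.** *Up to a constant factor, $G_\Omega$ does not depend on $a$. Moreover, if $\alpha,\alpha',\beta,\beta'$ are distinct, then*
$$\frac{Z_\Omega(a,b)Z_\Omega(a',b')}{Z_\Omega(a',b)Z_\Omega(a,b')}\longrightarrow\left|\frac{(\beta-\alpha')(\beta'-\alpha)}{(\beta-\alpha)(\beta'-\alpha')}\right|^{2\sigma}. \tag{19}$$

*Proof.* Let $q=(f_a/f_{a'})\circ\phi^{-1}$. Since $w(a,e_v)-w(a',e_v)=w(a,a')+O(1)$, (7) shows that $\arg q$ oscillates by less than $1$ in $\mathbb H$.

Apply (17), with $\Omega'=\Omega$, to half-annuli around a point $\beta\ne\alpha,\alpha'$. It shows that $q$ has a nonzero limit at $\beta$, and that
$$\frac{q(\beta)}{q(\beta')}=\lim\frac{F_{\Omega,a}(b)F_{\Omega,a'}(b')}{F_{\Omega,a'}(b)F_{\Omega,a}(b')}.$$
As $\beta$ increases, $w(a,b)-w(a',b)$ is constant, except for a jump of $-2\pi$ at $\alpha$ and a jump of $2\pi$ at $\alpha'$. This determines the boundary values of the bounded harmonic function $\arg q$, up to an additive constant. Hence $q(\zeta)$ is a multiple of $\big((\zeta-\alpha')/(\zeta-\alpha)\big)^{2\sigma}$. Both statements follow. $\square$

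Let $\Omega'_\delta\subseteq\Omega_\delta$ be a second convergent sequence, with maps $\psi_\delta\to\psi$. Say that the two *share* $\beta\in\mathbb R$ if the preimage under $\phi_\delta$ of a fixed half-disc centred at $\beta$ lies in $\Omega'_\delta$, and the same holds in the limit. By reflection, $\psi_\delta\circ\phi_\delta^{-1}$ converges in a neighbourhood of $\beta$ to $h=\psi\circ\phi^{-1}$. We normalize the maps so that all points considered are finite.

**Lemma 13.** *Let $a\in\partial\Omega$ and $a'\in\partial\Omega'$, with $\phi_\delta(a)\to\alpha$ and $\psi_\delta(a')\to\alpha'$. Let $\beta,\beta'$ be distinct shared points, away from $a$ and $a'$. Then*
$$\frac{Z_{\Omega'}(a',b)\,Z_\Omega(a,b')}{Z_{\Omega'}(a',b')\,Z_\Omega(a,b)}\longrightarrow\Big(\frac{k(\beta)}{k(\beta')}\Big)^\sigma,\qquad k(\zeta)=\frac{h'(\zeta)(\zeta-\alpha)^2}{(h(\zeta)-\alpha')^2}. \tag{20}$$
*Furthermore, if the sequences share a point, then $G_{\Omega'}/G_\Omega$ is constant.*

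*Proof.* Put
$$Y(a,b)=\frac{Z_\Omega(a,b)}{Z_\Omega}\,|\phi_\delta(a)-\phi_\delta(b)|^{2\sigma},$$
and define $Y'$ in the same way in $\Omega'$. By (19), $Y(e_1,e_2)Y(e_3,e_4)\sim Y(e_1,e_4)Y(e_3,e_2)$ for any four boundary edges with distinct limits. Repeated use of this relation gives, for auxiliary edges $p,q,p',q'$ with further distinct limits,
$$\Big(\frac{Y(a,b)}{Y(a,b')}\Big)^2\sim\frac{Y(b,p)Y(b,q)/Y(p,q)}{Y(b',p')Y(b',q')/Y(p',q')}.$$
The same holds for $Y'$, with $a'$ in place of $a$.

Let $\delta\to0$. Then let the limits of $p,q$ tend to $\beta$, and those of $p',q'$ tend to $\beta'$. By (16), the quotient $Y'/Y$ tends to $h'(\beta)^{2\sigma}$ on each pair from $\{b,p,q\}$. Likewise it tends to $h'(\beta')^{2\sigma}$ on each pair from $\{b',p',q'\}$. Hence
$$\frac{Y'(a',b)\,Y(a,b')}{Y'(a',b')\,Y(a,b)}\longrightarrow\Big(\frac{h'(\beta)}{h'(\beta')}\Big)^\sigma,$$
which is (20).

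For the last statement, note that the shared points contain an interval. Along it, the phase of $F_{\Omega',a'}(b)/F_{\Omega,a}(b)$ does not depend on $b$. By (17) and (20), the quotient of the two limiting observables, viewed in $\mathbb H$, has boundary values proportional to $k^\sigma$ on this interval. By reflection and analytic continuation, the quotient is a multiple of $(k\circ\phi)^\sigma$ throughout the smaller limit domain. This says exactly that $G_{\Omega'}/G_\Omega$ is constant. $\square$

*Proof of Theorem 3.* By Radó's theorem, suitably normalized Riemann maps of the unit disc onto $\Omega_\delta$ converge uniformly on the closed disc. In particular, the sequence is convergent.

Fix $z\in D$. Let $\Delta_\delta$ be equilateral lattice triangles converging to a small triangle centred at $z$. Extend one side of $\Delta_\delta$ along its lattice line to a crosscut of $\Omega_\delta$. Let $\Omega'_\delta$ be the resulting subdomain that contains $\Delta_\delta$.

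The sequences $\Delta_\delta$ and $\Omega'_\delta$ share the midpoint of that side. The sequences $\Omega'_\delta$ and $\Omega_\delta$ share the first point of $\partial D$ on the ray from $z$ pointing away from the line. By Lemma 13, $G_\Omega$ is a multiple of $G_\Delta$ near $z$.

Rotation by $2\pi/3$ about the centre of $\Delta_\delta$ is a lattice symmetry, and its only effect is to move the source. By Lemma 12, it multiplies $G_\Delta$ by a constant. Since $G_\Delta(z)\neq0$, this constant is $1$, and therefore $G_\Delta'(z)=0$.

Thus $G_\Omega'(z)=0$ for every $z\in D$, so $G_\Omega$ is constant. We may take $\Psi=-1/(\phi-\alpha)$, and then every subsequential limit equals $(\Psi'/\Psi'(z_0))^\sigma$. By (7), the values on edges have the same limit. $\square$

### 3.4. Proof of Theorem 2

We use the following result of Kemppainen and Smirnov [KS17, Theorem 1.5 and Corollary 1.7]. Consider a stopping time $\tau$, and an annulus $A$ whose inner circle meets the boundary of $\Omega_\delta\setminus\gamma_\delta[0,\tau]$. A later crossing of $A$ is *unforced* if it lies in a component of $A\cap(\Omega_\delta\setminus\gamma_\delta[0,\tau])$ that does not separate the tip from $b_\delta$. Suppose that, whenever the ratio of the radii exceeds a fixed constant, an unforced crossing has conditional probability at most $1/2$. Then the conformal images of the curves in the unit disc are tight, every subsequential limit is a Loewner curve, and the driving functions converge along with the curves.

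A non-separating component touches only one of the two boundary arcs. The free sites in such components therefore form a $+$clean and a $-$clean set, and (3) verifies the hypothesis. Annuli with inner radius much smaller than $\delta$ admit no unforced crossing at all.

It remains to identify the driving function $\xi$ of a subsequential limit. We use the usual martingale argument [Sm06, CDHKS14]. Normalize $\phi_\delta$ so that $a_\delta\mapsto0$ and $b_\delta\mapsto\infty$. Let $g_t$ be the Loewner maps, with $g_t(\zeta)=\zeta+2t/\zeta+O(|\zeta|^{-2})$.

Stop when $t$ or $|\xi_t|$ first reaches a level $m$. For all but countably many $m$, this stopping time $\tau$ is almost surely continuous at the limit. The stopped hulls lie in a fixed bounded set. Take a large $y>0$, and boundary edges $b'$ with $\phi_\delta(b')\to y$.

After $j$ steps of $\gamma_\delta$, let $a_j$ be the tip, and let $\Omega_j$ be the component of the unvisited triangles adjacent to $b$. Up to the stopping time,
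$$M_j=\frac{Z_{\Omega_j}(a_j,b')\,Z_\Omega(a,b)}{Z_{\Omega_j}(a_j,b)\,Z_\Omega(a,b')}$$
is the density of the first $j$ steps of the path aimed at $b'$ with respect to those of the path aimed at $b$. It is therefore a martingale.

The visited triangles lie within $\delta$ of the curve. By the Beurling estimate, $(\Omega_j,a_j)$ and the slit domain marked at its tip have the same limits. The right side of (20) is Möbius invariant, so we may apply it at the shared points $y$ and $\infty$, with $h=g_t$. Since (20) holds along every convergent sequence, compactness shows that, uniformly over all stopped initial segments,
$$M_j=\left(\frac{y^2g_t'(y)}{(g_t(y)-\xi_t)^2}\right)^{\sigma}+o(1).$$
Here $t$, $g_t$ and $\xi_t$ refer to the discrete curve after $j$ steps.

These quantities are bounded. Hence, for the limiting curve, the main term stopped at $\tau$ is a martingale for every large $y$. Uniformly for $t\le\tau$, it equals
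$$1+\frac{2\sigma\xi_t}{y}+\frac{\sigma\big((2\sigma+1)\xi_t^2-6t\big)}{y^2}+O(y^{-3}).$$
We have $\sigma\ne0$ and $6/(2\sigma+1)=\kappa$. Letting $y\to\infty$ and then $m\to\infty$, we find that $\xi_t$ and $\xi_t^2-\kappa t$ are continuous local martingales. By Lévy's theorem, $\xi/\sqrt\kappa$ is a standard Brownian motion.

So the conformal images of $\gamma_\delta$ converge to $\mathrm{SLE}_\kappa$. The uniform convergence of the Riemann maps transfers this convergence to $D$. $\square$
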